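\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{geometry,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\HH{\mathbb H}\def\DD{\mathbb D}\def\PP{\mathbf P}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\Db{\mathrm D^b}\def\Kn{\mathrm K_{\mathrm{num}}}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\res}{res}
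\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[Stability manifolds of threefolds]{Stability manifolds of threefolds realize all finite homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite connected CW complex is homotopy equivalent to a connected component of the space of Bridgeland stability conditions on some smooth projective threefold. The threefold can be chosen with ample canonical bundle and with an Albanese morphism that contracts only finitely many curves. In particular, every finitely presented group is the fundamental group of such a component.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a smooth complex projective variety $X$, let $\Stab(X)$ be the complex manifold of stability conditions \cite{Bri07} on $\Db(X)$ that have the support property with respect to the whole numerical Grothendieck group $\Kn(X)$. It is now known to be non-empty \cite{Li26,LLL,Che26}. This paper is about its topology.

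The examples that have been computed gave rise to the expectation that the components of $\Stab(X)$ are contractible. The whole manifold is contractible for
\begin{itemize}
\item curves \cite{Bri07,Oka06,Mac07};
\item irregular surfaces and abelian threefolds of N\'eron--Severi rank one \cite{FLZ};
\item several classes of surfaces fibred over a curve of positive genus \cite{DV}.
\end{itemize}
The principal component is contractible for K3 surfaces of Picard rank one \cite{BB17} and for the plane \cite{Li17}. The results of Fu, Li and Zhao in the second item rest on their theorem that all stability conditions are geometric when the Albanese morphism is finite. They ask whether this hypothesis forces the polarized stability manifold to be contractible \cite[Question 4.10]{FLZ}.

In the other direction, Nordskova \cite{Nor26} showed that $\Stab(X)$ can have infinitely many components; see also \cite{OY}. Closest to our subject, Mao and Wu \cite{MW} realize the universal abelian cover of a hyperplane arrangement complement as a retract of a component of a linear section of a stability manifold. They raise the question of which homotopy types occur among the components of stability manifolds.

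We prove that all finite homotopy types occur. This already happens in dimension three, for varieties whose Albanese morphism fails to be finite only along finitely many curves.

\begin{Thm}[Theorem \ref{thm:final}]\label{thm:main}
Let $K$ be a finite connected CW complex. There is a smooth projective threefold $X$ such that a connected component of $\Stab(X)$ is homotopy equivalent to $K$. Moreover, $K_X$ is ample, and the Albanese morphism of $X$ contracts only finitely many curves.
\end{Thm}

\begin{Cor}
Every finitely presented group is the fundamental group of a connected component of the stability manifold of a smooth projective threefold.
\end{Cor}

Theorem \ref{thm:main} determines the homotopy type of an entire component of the full numerical stability manifold. This component contains no geometric stability condition, and we make no claim about the other components.

\subsection*{Sketch of the proof}
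Our threefold maps to a product of elliptic curves. The $\Pic^0$-invariance used in \cite{FLZ,LMPSZ} lets us restrict a stability condition to the category $\cN$ of objects supported on fibres. In Section \ref{sec:base} we study a flow that enlarges the base and fixes this restriction. It reduces Theorem \ref{thm:main} to finding a component of $\Stab(\cN)$ that has the right homotopy type and whose points all extend to $X$.

Some fibres contain two rational curves $C$ and $C'$ that meet in a point and have very negative normal bundles. We start from slope stability and raise the phase of $\cO_C(-1)$ by $2$, keeping the central charge. For slope stability, the locus where $\cO_C(-1)$ and $\cO_{C'}(-1)$ have the same phase is an ordinary wall. After the modification the support property fails along it, so it cannot be crossed (Proposition \ref{prop:closed}). Each such fibre therefore imposes a \emph{quadratic} inequality on a whole component. By prescribing numerical relations among the curves, we obtain a system of inequalities whose solution set is homotopy equivalent to $K$. This step is a simple form of Mn\"ev's universality \cite{Mne88}.

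The main difficulty is to extend the modified stability conditions from $\cN$ to $X$. We do this by tilting twice at $\cO_C(-1)$ in $\Db(X)$. The key estimate, Proposition \ref{prop:estimate}, shows that when the base is large, the other stable objects of nearby phase have few extensions with $\cO_C(-1)$ compared to their mass.

\section{Stability conditions over a product of elliptic curves}\label{sec:base}

\subsection{Generalities on stability conditions}
A stability condition $\sigma=(\cP,Z)$ is always assumed to have the support property with respect to a given lattice $\Lambda$. The \emph{stable factors} $S_j$ of an object $F$ are the Jordan--H\"older factors of its Harder--Narasimhan (HN) factors. We put
\[
m(F)=\sum_j|Z(S_j)|,\qquad \rho(F)=\sum_j|\Im Z(S_j)|,\qquad \hom^\bullet(G,F)=\sum_l\dim\Hom(G,F[l]).
\]
The support property says that $\|[F]\|\le C\,m(F)$ for some $C$. All three functions are subadditive in $F$ on exact triangles. For $\rho$ this follows from the long exact cohomology sequence for the heart $\cP((0,1])$. For the mass $m$, where it is due to Ikeda \cite{Ike21}, it follows by averaging $\rho$ over the rotations of $\sigma$.

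For $W\in\Hom(\Lambda,\C)$, let $\|W\|_\sigma$ be the supremum of $|W(S)|/|Z(S)|$ over all stable $S$. Let $d$ be Bridgeland's distance between slicings. We use the deformation theorem (\cite[Theorem 7.1]{Bri07}, \cite{Bay19}) in the following form.

\begin{Thm}\label{thm:def}
If $\|W\|_\sigma\le1/10$, then the segment from $Z$ to $Z+W$ lifts to a path from $\sigma$ to a stability condition $\sigma'$. We have $d(\sigma,\sigma')\le\|W\|_\sigma$ and $m_{\sigma'}\le2m_\sigma$.
\end{Thm}

We also need two elementary facts.

\begin{Lem}\label{lem:elem}
\begin{enumerate}
\item If $\sigma$ and $\sigma'$ have the same heart and $\|Z'-Z\|_\sigma\le1/10$, then $d(\sigma,\sigma')\le\|Z'-Z\|_\sigma$.
\item Let $E$ be stable with $\Ext^1(E,E)=0$, and let $F$ lie in a heart $\cP((\psi,\psi+1])$ containing $E$. If $\Hom(F,E)=0$, then the multiplicity of $E$ among the stable factors $S_j$ of $F$ is at most $\sum_j\ext^1(S_j,E)$. If $\Hom(E,F)=0$, it is at most $\sum_j\ext^1(E,S_j)$.
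\end{enumerate}
\end{Lem}
\begin{proof}
(a) Let $F$ be $\sigma$-semistable of phase $\phi\in(0,1]$. The $\sigma$-stable factors of a subobject of $F$ have phases in $(0,\phi]$. Hence the $Z'$-phase of this subobject is at most $\phi+\|Z'-Z\|_\sigma$. Quotients are treated in the same way.

(b) The functions $\hom(-,E)-\ext^1(-,E)$ and $\hom(E,-)-\ext^1(E,-)$ are superadditive on short exact sequences, and both take the value $1$ on $E$.
\end{proof}

\subsection{Restriction to the fibres}
Let $A=A_1\times\dots\times A_n$ be a product of elliptic curves, and let $a=(a_1,\dots,a_n)\colon X\to A$ be a morphism from a smooth projective variety. For a divisor $\Delta$ on $A_k$ we write $F(\Delta)=F\otimes a_k^*\cO(\Delta)$. If $\Delta$ is effective, $F|_\Delta$ denotes the cone of $F(-\Delta)\to F$.

The operators $\theta_k[F]=[F|_y]$, for $y\in A_k$, act on $\Kn(X)$. They commute and have square zero. Let $\Lambda$ be $\Kn(X)$ or a quotient lattice on which they act. A proper quotient will occur only in Section \ref{sec:geom}.

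Let $\cN\subset\Db(X)$ be the subcategory of objects whose support has finite image in $A$. Their classes form a sublattice $\Lambda_0\subset\Lambda$ that is killed by every $\theta_k$. We write $\Stab(\cN)$ for the stability manifold of $\cN$ with respect to $\Lambda_0$. The next two lemmas adapt arguments from \cite[Theorem 2.13]{FLZ}, \cite[Section 3]{LMPSZ} and \cite[Lemma 2.3]{Li26}.

\begin{Lem}\label{lem:fibre}
Let $\sigma\in\Stab_\Lambda(X)$.
\begin{enumerate}
\item If $F$ is supported over a finite subset of $A_k$, then its stable factors are supported over the same subset.
\item If $F\in\cP([\alpha,\beta])$ and $\Delta$ is an effective divisor on $A_k$, then $F|_\Delta\in\cP([\alpha,\beta+1])$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The group $\Pic^0(A_k)$ fixes $\sigma$ by \cite[Corollary 3.5.2]{Pol07}, and it fixes the isomorphism class of $F$. So it permutes the finitely many stable factors of $F$. Being divisible, it fixes each factor $S$. For an ample line bundle $H$, the complexes $Ra_{k*}(S\otimes H^l)$ are then $\Pic^0$-invariant, and so have finite support \cite[Lemma 2.12]{FLZ}. Taking $l\gg0$ shows that $S$ is supported over a finite set. The claim follows, because objects supported over different points are orthogonal.

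(b) Let $G$ be an HN factor of $F|_\Delta$. By (a) we have $G(\Delta)\cong G$. If $G$ is the first factor, it maps non-trivially to $F$ or to $F(-\Delta)[1]$, hence to $F$ or to $F[1]$. If $G$ is the last factor, it receives a non-zero map from $F$ or from $F[1]$.
\end{proof}

By (a), restriction defines a continuous map $\res\colon\Stab_\Lambda(X)\to\Stab(\cN)$. It is constant along any path on which $Z|_{\Lambda_0}$ is constant.

\begin{Lem}\label{lem:unique}
Two stability conditions $\sigma,\sigma'$ with the same central charge and the same restriction to $\cN$ are equal.
\end{Lem}
\begin{proof}
Let $\cD_k$ consist of the objects whose support has finite image in $A_1\times\dots\times A_k$. Both conditions restrict to each $\cD_k$, and they agree on $\cD_n=\cN$. Suppose they agree on $\cD_k$. Take $G\in\cP(\phi)$ and $F\in\cP'(\psi)$ in $\cD_{k-1}$ with $\phi>\psi+1$.

For every $y\in A_k$, the object $F|_y$ lies in $\cD_k$ and has phases at most $\psi+1$. Thus $\Hom(G,F|_y[l])=0$ for $l\le0$. This says that all derived fibres of $Ra_{k*}R\mathcal Hom(G,F)$ lie in positive degrees. The same is then true of the complex itself, so $\Hom(G,F)=0$.

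By symmetry, the two restrictions to $\cD_{k-1}$ have distance at most $1$. Stability conditions with equal central charges and distance at most $1$ coincide; the proof of \cite[Lemma 4.7]{FLZ} shows this in any triangulated category. We conclude by descending induction on $k$.
\end{proof}

\subsection{Enlarging the base}
For $t\in\R_{\ge0}^n$ and $W\in\Hom(\Lambda,\C)$, put $W^t=W\circ\prod_k(1-it_k\theta_k)$. Central charges of this shape appear in Liu's product construction \cite{Liu21}.

\begin{Prop}\label{prop:flow}
For every $\sigma\in\Stab_\Lambda(X)$ and $t\in\R^n_{\ge0}$, there is a unique stability condition $\sigma^t$ with central charge $Z^t$ and $\res\sigma^t=\res\sigma$. It satisfies $m_{\sigma^t}\ge m_\sigma$ and $\|Z^t\circ\theta_k\|_{\sigma^t}\le2/t_k$.
\end{Prop}
\begin{proof}
By Lemma \ref{lem:unique} we may treat the variables one at a time, in any order. So let $Z^s=Z-isZ\circ\theta_k$. Lift this path to stability conditions $\sigma^s$, with masses $m_s$, on a maximal interval $[0,T)$. If $S$ is $\sigma^s$-stable, Lemma \ref{lem:fibre}(b) gives
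\[
\frac{d}{ds}\log|Z^s(S)|=\Im\frac{Z^s(S|_y)}{Z^s(S)}\ge0 .
\]
The $\sigma^s$-stable factors $S_j$ of an object $F$ remain stable for $s'$ near $s$. So $m_{s'}(F)\le\sum_j|Z^{s'}(S_j)|$, with equality at $s'=s$. The continuous function $m_s(F)$ therefore has non-negative lower left derivative everywhere, and is non-decreasing. It follows that the support property holds with a constant independent of $s$. Theorem \ref{thm:def} now gives $T=\infty$.

Finally, a $\sigma^s$-stable object $S$ satisfies $s|Z(\theta_k[S])|\le|Z^s(S)|+m_0(S)\le2|Z^s(S)|$.
\end{proof}

We call $\sigma$ \emph{$\delta$-small} if $0<\delta\le1/10$ and $\|Z\circ\theta_k\|_\sigma\le\delta$ for all $k$. For $I\subset\{1,\dots,n\}$, put $\theta_I=\prod_{k\in I}\theta_k$.

\begin{Lem}\label{lem:small}
Let $\sigma$ be $\delta$-small and let $F\in\Db(X)$.
\begin{enumerate}
\item If $\Delta$ is an effective divisor of degree $N\le1/(10\delta)$ on $A_k$, then
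\[m(F|_\Delta)\le3m(F),\qquad\rho(F|_\Delta)\le3\rho(F)+7N\delta\,m(F).\]
\item For every $I$, the class $\theta_I[F]$ is represented by an object of mass at most $(60\delta)^{|I|}m(F)$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma \ref{lem:unique}, the twist of $\sigma$ by $a_k^*\cO(\Delta)$ is the deformation of Theorem \ref{thm:def} with $W=-NZ\circ\theta_k$. So for $S$ stable, $S(-\Delta)$ has mass at most $2m(S)$, and its phases are within $N\delta$ of $\phi(S)$. Part (a) follows by subadditivity.

Now take $\Delta$ reduced of degree $\lfloor1/(10\delta)\rfloor$. Then $F|_\Delta$ is the direct sum of the $F|_y$ for $y\in\Delta$, so one of them has mass at most $60\delta\,m(F)$. Repeating this proves (b).
\end{proof}

We will use the following observation twice. Suppose a continuous semiflow on a manifold preserves an open subset, and every orbit enters this subset. Then every compact set is carried into the subset in finite time, so the inclusion is a homotopy equivalence.

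\begin{Prop}\label{prop:homotopy}
Assume that $\Lambda_0\otimes\R=\bigcap_k\ker\theta_k$. If $V\subset\Stab(\cN)$ is open and contained in the image of $\res$, then $\res^{-1}(V)\to V$ is a homotopy equivalence.
\end{Prop}
\begin{proof}
Let $\cS$ be the space of pairs $(\tau,Z')$, where $\tau\in V$ and $Z'\in\Hom(\Lambda,\C)$ extends the central charge of $\tau$. It is an affine bundle over $V$. The natural map $\res^{-1}(V)\to\cS$ is a local homeomorphism, and it is injective by Lemma \ref{lem:unique}. Write $t$ also for $(t,\dots,t)$. By Proposition \ref{prop:flow}, the semiflow $(\tau,Z')\mapsto(\tau,Z'^{\,t})$ preserves the image of this map. It remains to show that every orbit enters the image.

Given $(\tau,Z')$, choose $\sigma=(\cP,Z)$ with $\res\sigma=\tau$. By hypothesis $W=Z'-Z$ has the form $\sum_kW_k\circ\theta_k$. Hence $W^t=\sum_{I\ne\emptyset}t^{|I|-1}W_I\circ\theta_I$, with $W_I$ independent of $t$. For $t\ge20$ the condition $\sigma^t$ is $(2/t)$-small. The support property of $\sigma$, the inequality $m_\sigma\le m_{\sigma^t}$ and Lemma \ref{lem:small}(b) give
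\[\|\theta_I[F]\|\le Ct^{-|I|}m_{\sigma^t}(F),\]
with $C$ independent of $t$ and $F$. So $\|W^t\|_{\sigma^t}=O(1/t)$. For large $t$, Theorem \ref{thm:def} deforms $\sigma^t$ to a stability condition over $\tau$ with central charge $Z'^{\,t}$.
\end{proof}

\subsection{Geometric stability conditions on threefolds}\label{sec:geom}
We need Li's stability conditions for arbitrary real parameters. A similar extension with two real weights is in \cite[Proposition 4.3]{Che26}.

Let $A_0$ be an elliptic curve and let $n=n_1+\dots+n_s$. Let $\pi\colon A_0^n\to\PP=\prod_j\PP^{n_j}$ be the quotient by $\mathsf W=\{\pm1\}^n\rtimes\prod_j\mathfrak S_{n_j}$. On $A_0^n$ we use the lattice $\Lambda$ given by the $2^n$ numbers $\int\theta_I\ch$. We quote the following.

\begin{Thm}\label{thm:li}
\begin{enumerate}
\item \textup{(\cite[Theorem 5.9]{Liu21}, \cite[Theorem 4.5]{LMPSZ})} There is $\sigma_0\in\Stab_\Lambda(A_0^n)$ with central charge $-\int\prod_k(1-i\theta_k)\ch$, for which skyscraper sheaves are stable of phase $1$.
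\item \textup{(\cite[Section 6]{Li26}, in the form of \cite[Propositions 3.2 and 3.4, Theorem 4.1]{GRRZ})} For every smooth subvariety $\iota\colon X\hookrightarrow\PP$ there is $N>0$ with the following property. Let $\sigma\in\Stab_\Lambda(A_0^n)$ be $\mathsf W$-invariant, with $\cP(\phi)\otimes\pi^*\cO(N,\dots,N)\subset\cP(\le\phi+1)$ for all $\phi$. Then the preimages of the $\cP(\phi)$ under $\pi^*\iota_*$, with the central charge $Z\circ\pi^*\iota_*$, form a geometric stability condition on $X$ with respect to the image of $\iota_*\colon\Kn(X)\to\Kn(\PP)$.
\end{enumerate}
\end{Thm}

The references for (b) also assume the Bayer property and the stability of skyscraper sheaves. Both hold for every $\sigma$ on $A_0^n$, by Lemma \ref{lem:fibre}(b) and \cite[Theorem 1.1]{FLZ}, and both pass to the quotients.

\begin{Prop}\label{prop:geom}
Let $X$ be a smooth projective threefold, and let $B,\omega\in N^1(X)_\R$ with $\omega$ ample. There is $\sigma\in\Stab(X)$ for which all skyscraper sheaves are stable of phase $1$, and $Z(F)=-\chi(F)+(B+i\omega)\cdot\ch_2(F)$ for all sheaves $F$ of dimension at most one.
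\end{Prop}
\begin{proof}
Choose a basis of $N^1(X)_\R$ consisting of very ample classes $H_j$, such that $\omega=\sum_jy_jH_j$ with all $y_j>0$. These classes define an embedding $\iota\colon X\hookrightarrow\PP$. By hard Lefschetz they generate the numerical ring of $X$ over $\Q$, so $\iota_*$ is injective on $\Kn(X)$.

Apply Proposition \ref{prop:flow} to $\sigma_0$, with $t_k=\lambda y_j-1$ for $k$ in the $j$-th block and $\lambda\gg0$. Fix $x\in\R^s$ and put $w_k=x_j+i\lambda y_j$ for $k$ in the $j$-th block. By Lemma \ref{lem:small}(b), the charge $-\int\prod_k(1-w_k\theta_k)\ch$ differs from that of $\sigma_0^t$ by a functional of norm $O(1/\lambda)$. So it belongs to a stability condition $\sigma(x)$ at distance $O(1/\lambda)$ from $\sigma_0^t$.

By Lemma \ref{lem:unique}, $\sigma(x)$ is $\mathsf W$-invariant, and its twist by $\pi^*\cO(N,\dots,N)$ is $\sigma(x+(2N,\dots,2N))$. Thus Theorem \ref{thm:li}(b) applies for large $\lambda$. On sheaves of dimension at most one, the resulting central charge is a positive multiple of
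\[-\chi(F)+\tfrac12\Big(\sum_j(x_j+i\lambda y_j)H_j-\iota^*K_\PP\Big)\cdot\ch_2(F).\]
Choose $x$ so that the real part of the coefficient is $B$, and rescale the two axes of $\C$.
\end{proof}

\section{Tilting at a rigid sheaf}\label{sec:tilt}

We keep the morphism $a\colon X\to A$ and take $\Lambda=\Kn(X)$.

\begin{Def}
Let $\tau\in\Stab(\cN)$, and let $E$ be a $\tau$-stable object supported over a point $p\in A$. We call $E$ \emph{isolated} if the following hold.
\begin{enumerate}
\item $\Ext^1(E,E)=0$.
\item The phases of the stable objects over $p$, other than the shifts of $E$, are bounded away from $\phi(E)+\Z$.
\item For each $G$ supported over $p$, the ratio $\hom^\bullet(G,S)/m(S)$ is bounded as $S$ runs through the stable objects over $p$.
\end{enumerate}
\end{Def}
By Serre duality, (c) is equivalent to the same statement for $\hom^\bullet(S,G)$.

\subsection{Extensions with objects of nearby phase}
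The idea of the next proof is Fitting's lemma. Up to an error of small mass, a local coordinate on $A$ splits an object into a part where it is nilpotent and a part where it is invertible. Only the first part has extensions with sheaves on the fibre.

\begin{Prop}\label{prop:estimate}
Let $E$ be isolated for $\tau$, of phase $0$ and supported over $p$. Let $G$ be a shift of a coherent sheaf on the scheme-theoretic fibre $a^{-1}(p)$. There is a constant $C$ such that every $\delta$-small $\sigma$ with $\res\sigma=\tau$ satisfies the following.
\begin{enumerate}
\item $\hom^\bullet(G,F)\le Cm(F)$ for all $F\in\Db(X)$.
\item Let $J\ge1$ be an integer with $2^J\delta\le1/10$. If $F\in\cP((-\frac12,\frac12])$ and $\Hom(F,E)=0$, then
\[\hom^\bullet(G,F)\le C\big(\rho(F)+(J^{-1}+2^J\delta)\,m(F)\big).\]
\end{enumerate}
\end{Prop}
\begin{proof}
Write $b=\hom^\bullet(G,-)$ and $p=(p_1,\dots,p_n)$. For $N\ge1$, the equation of the divisor $Np_k$ annihilates $G$. Hence
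\begin{equation}\label{eq:inj}
\Hom(G,F[l])\to\Hom(G,F|_{Np_k}[l])\quad\text{is injective for all }l.
\end{equation}
Restricting successively to $p_1,\dots,p_n$ produces an object over $p$ of mass at most $3^nm(F)$. This proves (a).

For (b), put $\cH=\cP((-\frac12,\frac12])$ and fix $k$. By Lemma \ref{lem:fibre}(b), the object $F|_{Np_k}$ has cohomology with respect to $\cH$ only in degrees $-1$ and $0$. Call these cohomology objects $T_N$ and $Q_N$. For $N\le2^J$, Lemma \ref{lem:small} shows that both have mass at most $3m(F)$, and that their value of $\rho$ is at most
\[\rho'=3\rho(F)+7\cdot2^J\delta\,m(F).\]
Also $\Hom(Q_N,E)=\Hom(F|_{Np_k},E)=0$, because $\Hom(F,E)=0$ and $\Hom(F(-Np_k)[1],E)\cong\Hom(F[1],E)=0$.

The triangle $F|_{Np_k}\to F|_{2Np_k}\to F|_{Np_k}$ gives an exact sequence $0\to T_N\to T_{2N}\to T_N$. Let $I_N$ be the image of the last map. Then $\Re Z(I_N)=\Re Z(T_{2N})-\Re Z(T_N)$, and $\Re Z\ge0$ on $\cH$. Summing over $N=1,2,4,\dots,2^{J-1}$, we find one such $N$ with $\Re Z(I_N)\le3m(F)/J$.

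For an object of $\cH$, the number $\rho$ is the maximum of $\Im Z$ on its subobjects minus the minimum of $\Im Z$ on its quotients. Since $I_N$ is a subobject of $T_N$ and a quotient of $T_{2N}$, we get $\rho(I_N)\le2\rho'$. Therefore
\[m(I_N)\le3m(F)/J+2\rho'.\]

Suppose a map $G\to F[l]$ becomes zero in $Q_{2N}[l]$. Its composite with $F[l]\to F|_{2Np_k}[l]$ then lifts to $T_{2N}[l+1]$. So its composite with $F[l]\to F|_{Np_k}[l]$ factors through $I_N[l+1]$. By \eqref{eq:inj} and (a),
\[b(F)\le b(Q_{2N})+b(I_N)\le b(Q_{2N})+C\big(3m(F)/J+2\rho'\big).\]

The object $Q_{2N}$ satisfies the same hypotheses as $F$. By Lemma \ref{lem:fibre}(a) it is supported over $p_k$, and over every other $p_l$ over which $F$ is supported. We perform this step for $k=1,\dots,n$ in turn. This reduces (b) to the inequality $b(Q)\le C\rho(Q)$ for objects $Q\in\cH$ supported over $p$ with $\Hom(Q,E)=0$.

Since $E$ is isolated, the stable factors of $Q$ other than $E$ have total mass at most a constant times $\rho(Q)$. By Lemma \ref{lem:elem}(b), the multiplicity of $E$ obeys a bound of the same kind. Hence so do $m(Q)$ and $b(Q)$.
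\end{proof}

\subsection{The double tilt}
Let $\cA$ be a heart and let $E\in\cA$ be simple with $\Ext^1(E,E)=0$. The direct sums of copies of $E$ form a torsion class, with torsion-free class $E^\perp=\{F\in\cA:\Hom(E,F)=0\}$. The tilted heart $\cA_1=\langle E^\perp,E[-1]\rangle$ of \cite{HRS} has $E[-1]$ as a simple object. Tilting $\cA_1$ in the same way at $E[-1]$ gives a heart $\cA_2$, in which $E[-2]$ is simple.

We recall the standard effect on other simple objects. If $S\not\cong E$ is simple in $\cA$, then the universal extension
\begin{equation}\label{eq:mut}
0\to S\to S_1\to E\otimes\Ext^1(E,S)\to0
\end{equation}
is simple in $\cA_1$. Indeed, let $M\subset S_1$ be a subobject in $\cA_1$. The objects $H^0_\cA(M)$ and $S_1/M$ lie in $E^\perp$. Apart from a single copy of $S$, their composition factors are copies of $E$, so one of the two objects vanishes. If $H^0_\cA(M)=0$, then $M$ is a sum of copies of $E[-1]$, and $M=0$ because $\Ext^1(E,S_1)=0$.

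\begin{Prop}\label{prop:tilt}
Let $\sigma=(\cA,Z)\in\Stab(X)$. Let $E\in\cA$ be stable with $Z(E)=-1$ and $\Ext^1(E,E)=0$. Put $b=\hom^\bullet(E,-)$ and $e=b(E)$. Suppose there is $C$ such that
\begin{equation}\label{eq:hyp}
b(S)\le\frac{m(S)}{2(1+e)(3+e)}+C\Im Z(S)
\end{equation}
for all stable $S\in\cA$ other than $E$. Then $(\cA_2,Z)\in\Stab(X)$.
\end{Prop}
\begin{proof}
Masses and cohomology objects are taken with respect to $\sigma$ unless stated otherwise. By \eqref{eq:hyp} and Lemma \ref{lem:elem}(b), there is $C_1$ such that
\begin{equation}\label{eq:b}
(3+e)\,b(F)\le\tfrac12m(F)+C_1\Im Z(F)\qquad\text{for all }F\in E^\perp.
\end{equation}
For $F\in\cA$, let $F^+\subset F$ be the part of the HN filtration with phases greater than $\frac12$. It minimizes $\Re Z$ among the subobjects of $F$, and
\begin{equation}\label{eq:m}
m(F)\le\Im Z(F)+\Re Z(F)-2\Re Z(F^+).
\end{equation}

\emph{Step 1: positivity.} An object $M\in\cA_2$ has cohomology objects $F$, $E^{k_1}$ and $E^{k_2}$ in degrees $0$, $1$ and $2$. Thus $Z(M)=Z(F)+k_1-k_2$. Since $E[-2]\in\cA_2$, we have $\Hom(E,M[l])=0$ for $l\le1$. Applying $\Hom(E,-)$ to the truncation triangles of $M$ gives $\Hom(E,F)=\Ext^1(E,F)=0$ and
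\begin{equation}\label{eq:k}
k_1\le b(F),\qquad k_2\le\hom(E[-2],M)+(1+e)\,b(F).
\end{equation}
Clearly $\Im Z(M)\ge0$. If equality holds, then $Z(M)\le-\frac12m(F)-k_2$ by \eqref{eq:b} and \eqref{eq:k}. This is negative unless $M=0$. So $Z$ is a stability function on $\cA_2$.

\emph{Step 2: the number $w(M)=\sup\{-\Re Z(M'):M'\subset M\text{ in }\cA_2\}$ is finite.} For such an $M'$, the object $F'=H^0(M')$ is a subobject of $F$. The numbers $\hom(E[-2],M')$, $\Im Z(F')$, $-\Re Z(F')$ and $-\Re Z(F'^+)$ are therefore bounded above in terms of $M$. By \eqref{eq:k}, \eqref{eq:b} and \eqref{eq:m},
\[-\Re Z(M')\le-\Re Z(F')+\tfrac12m(F')+O(1)\le-\tfrac12\Re Z(F')+O(1),\]
which is bounded above.

\emph{Step 3: a bound on classes.} We have $\Hom(E,F/F^+)=0$. Hence $\Hom(E,F^+)=\Ext^1(E,F^+)=0$, and so $F^+\in\cA_2$. The cone of $F^+\to M$ is an iterated extension of $F/F^+\in\cA_1$ and of copies of $E[-1]$ and $E[-2]$. So the kernel of $F^+\to M$ in $\cA_2$ is a sum of copies of $E[-2]$, and there are at most $b(F^+)$ of them. Looking at the image of this map, we obtain
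\[-\Re Z(F^+)\le w(M)+b(F^+).\]
Moreover $\hom(E[-2],M)\le w(M)$, since $E[-2]$ is simple. Substituting these bounds and \eqref{eq:k} in \eqref{eq:m} gives
\[m(F)\le2|Z(M)|+3w(M)+(1+e)\,b(F)+2b(F^+).\]
By \eqref{eq:b}, the last two terms add up to at most $\frac12m(F)+C_1\Im Z(M)$. Hence $m(F)$, $k_1$ and $k_2$ are all bounded by a fixed multiple of $|Z(M)|+w(M)$. The support property of $\sigma$ gives a constant $C_2$ with
\begin{equation}\label{eq:class}
\|[M]\|\le C_2\big(|Z(M)|+w(M)\big)\qquad\text{for all }M\in\cA_2.
\end{equation}

\emph{Step 4: conclusion.} Consider the subobjects $M'\subset M$ with $\Re Z(M')\le\max\{0,\Re Z(M)\}$. They have bounded $|Z(M')|$, and $w(M')\le w(M)$. By \eqref{eq:class} they have only finitely many classes. So the HN polygon of $M$ is polyhedral on the left, and $M$ has an HN filtration by \cite[Proposition 3.3]{Bay19}. If $M$ is semistable, then $w(M)\le|Z(M)|$, and \eqref{eq:class} is the support property.
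\end{proof}

For a stable rigid object $E$ of any phase, use the $\C$-action to give $E$ phase $1$ and mass $1$, replace the heart $\cA$ by $\cA_2$, and undo the $\C$-action. We call the result the \emph{double tilt at $E$}. It has the original central charge, and the phase of $E$ has increased by $2$.

\begin{Thm}\label{thm:tilt}
Let $\sigma\in\Stab(X)$. Let $E$ be a Cohen--Macaulay sheaf on a scheme-theoretic fibre of $a$ that is isolated for $\res\sigma$. If all $t_k$ are large, then the double tilt of $\sigma^t$ at $E$ lies in $\Stab(X)$.
\end{Thm}
\begin{proof}
Normalize so that $\phi(E)=0$ and $Z(E)=1$, and let $\eta>0$. By Proposition \ref{prop:tilt}, it suffices to show for large $t$ that
\[\hom^\bullet(E,S)\le\eta\,m(S)+C\rho(S)\]
for all $\sigma^t$-stable $S\not\cong E$ with phase in $(-\frac12,\frac12]$. If the phase is $\frac12$, this is Proposition \ref{prop:estimate}(a). Otherwise we use that $\Hom(S,E)=0$ or $\Hom(E,S)=0$.

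In the first case, apply Proposition \ref{prop:estimate}(b) with $G=E$. Its constant does not depend on $t$. So we may first choose $J$ large, and then make $\delta$ small by Proposition \ref{prop:flow}.

In the second case, let $\DD=R\mathcal Hom(-,\cO_X)$. The dual of $\sigma^t$ has slices $\DD\cP(-\phi)$ and central charge $\overline{Z^t\circ\DD}$. It is $\delta$-small whenever $\sigma^t$ is, and $\DD E$ is isolated for its restriction. We have $\Hom(\DD S,\DD E)=0$, and Serre duality gives $\hom^\bullet(E,S)=\hom^\bullet(\DD(E\otimes K_X),\DD S)$. As $\DD(E\otimes K_X)$ is a shifted sheaf on the fibre, Proposition \ref{prop:estimate}(b) applies again.
\end{proof}

\section{Threefold case}

\subsection{Configurations of vectors}
Let $\HH$ be the upper half-plane, and put $\det(u,v)=\Im(\bar uv)$ for $u,v\in\C$. The following is a homotopy version of Mn\"ev's theorem \cite{Mne88} for plane vectors subject to linear relations.

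\begin{Prop}\label{prop:mnev}
Let $K$ be a finite connected CW complex. There are a finite-dimensional $\Q$-vector space $L$ and finitely many pairs $d_j,d'_j\in L$, which together span $L$, such that
\[U_\infty=\{z\in\Hom_\Q(L,\C):z(d_j),z(d'_j)\in\HH\text{ and }\det(z(d_j),z(d'_j))>0\text{ for all }j\}\]
is homotopy equivalent to $K$.
\end{Prop}
\begin{proof}
We may assume that $K$ is a simplicial complex. After barycentric subdivision it is a flag complex, with vertices $1,\dots,N$. On the polytope $\{x\in\R^N_{\ge0}:1\le\sum x_k\le2\}$, let $f$ be the maximum of $0$ and the products $x_kx_l$ over all non-edges $\{k,l\}$. The zero set of $f$ is homeomorphic to $K\times[1,2]$. Since $f$ is continuous and semi-algebraic, $\{f<\epsilon\}$ is homotopy equivalent to this zero set for small rational $\epsilon>0$; see \cite{Dur83}. Removing the boundary of the polytope does not change the homotopy type. So $K$ is homotopy equivalent to
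\[\Omega=\Big\{x\in\R^N_{>0}:1<\sum x_k<2,\quad x_kx_l<\epsilon\text{ for all non-edges }\{k,l\}\Big\}.\]

Let $L$ have the basis $e_1,e_2,p_k,q_k,o_k$ for $1\le k\le N$. Consider the maps $z\colon L\to\C$ with
\[z(e_1)=1,\quad z(e_2)=i,\quad z(p_k)=\alpha_k+ix_k,\quad z(q_k)=\gamma_k+i\beta_k,\quad z(o_k)=\xi_k+i\eta_k .\]
Let $R$ be the bounded open set of such maps defined by
\begin{gather*}
1<\textstyle\sum x_k<2,\qquad\tfrac12<\alpha_k<1,\qquad0<\beta_k<\epsilon,\qquad0<x_k<\eta_k<\xi_k<\gamma_k<3,\\
\alpha_k\beta_l>x_k\gamma_l\quad\text{whenever $\{k,l\}$ is a non-edge.}
\end{gather*}
A linear projection of an open set with convex fibres is a homotopy equivalence onto its image, since a partition of unity provides a section. We forget the variables $(\xi,\eta)$, then $\gamma$, then $\beta$, then $\alpha$. At each stage the fibres are convex, and the final image is $\Omega$. Hence $R\simeq K$.

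Each linear inequality defining $R$ asks that $\Re$, $\Im$ or $\Re-\Im$ be positive on $z(w)$ for some $w\in L$. The quadratic ones read $\det(z(p_k),z(q_l))>0$. So every inequality has the form $\det(z(d),z(w))>0$, where $d$ is one of $e_1$, $e_2$, $e_1+e_2$ and $p_k$. For these $d$ we have $(\Re+\Im)z(d)>\frac12$ on $R$. Replace $w$ by $d'=w+Md$ with $M\gg0$. This does not change the inequality, and makes $(\Re+\Im)z(d')$ positive on $R$.

Take these pairs $(d,d')$ together with $(e_1,e_2)$. Then $U_\infty$ is the set of composites $g\circ z$, where $z\in R$ and $g\in\mathrm{GL}_2^+(\R)$ sends all $z(d_j)$ and $z(d_j')$ into $\HH$. Forget the first row of $g$, and then the second. The fibres are convex. They are non-empty, because $\Re+\Im$ is an admissible second row. Thus $U_\infty\simeq R$.
\end{proof}

Pick $z_0\in U_\infty$, and choose a rational basis of $L^\vee$ consisting of functionals close to $\Im z_0$. After scaling it, we have $L=\Q^r$, and all coordinates of the $d_j$ and $d'_j$ are integers that are at least $3$. For $z\in U_\infty$ put
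\[u_j=z(2d_j+d'_j),\qquad v_j=z(d_j+2d'_j).\]
Then $\det(u_j,v_j)>0$ and $\frac12<\Im v_j/\Im u_j<2$. Define
\[U=\{z\in U_\infty:\det(u_j,v_j)<\Im u_j\text{ for all }j\}.\]
The semiflow $z\mapsto e^{-t}\Re z+i\Im z$ on $U_\infty$ preserves $U$, and every orbit enters $U$. Hence
\begin{equation}\label{eq:U}
U\simeq K.
\end{equation}

\subsection{Construction of the threefold}
Let $A=A_1\times A_2\times A_3$ with pairwise non-isogenous factors, and let $Y=A\times(\PP^3)^r$. For each $j$ choose the following three curves, placing all of them in distinct fibres of $Y\to A$:
\begin{itemize}
\item smooth curves $D_j$ and $D'_j$ of genus one, with multidegrees $d_j$ and $d'_j$;
\item a nodal curve $\Gamma_j=C_j\cup C'_j$, where $C_j$ and $C'_j$ are smooth rational curves that meet in one point, with multidegrees $2d_j+d'_j$ and $d_j+2d'_j$.
\end{itemize}
Let $\Gamma$ be the union of all these curves.

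\begin{Prop}\label{prop:X}
There is a smooth threefold $X\subset Y$ containing $\Gamma$ with the following properties.
\begin{enumerate}
\item $K_X$ is ample, the projection $a\colon X\to A$ is the Albanese morphism, and $a$ has finite fibres on $X\setminus\Gamma$.
\item If $C$ is a component of some $\Gamma_j$, then $N_{\Gamma_j/X}|_C$ and $N_{C/X}$ are sums of line bundles of degree at most $-6$.
\item $\Lambda_0\otimes\R=\bigcap_k\ker\theta_k$, and the Euler characteristic and the multidegree identify $\Lambda_0\otimes\Q$ with $\Q\oplus L$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $H$ be very ample on $Y$. We cut $Y$ successively by $3r$ general sections of $\cI_\Gamma(lH)$, with $l$ large at each step. The curve $\Gamma$ is reduced and has only nodes, so each intersection is smooth by \cite[Theorem 7]{AK79}. Adjunction shows that $K_X$ is ample. By the Lefschetz hyperplane theorem, $a$ is the Albanese morphism, and $N^1(X)_\Q$ is spanned by the fibre classes $\theta_k$ and the $r$ hyperplane classes.

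Suppose $\cI_\Gamma(l_0H)$ is globally generated. Vanishing on a positive-dimensional subvariety not contained in $\Gamma$ imposes at least $l-l_0+1$ conditions on sections of $\cI_\Gamma(lH)$. The fibres over $A$ form a three-dimensional family. So for large $l$, each cut lowers the maximal fibre dimension away from $\Gamma$ by one. This proves (a).

The differential of the first equation is a general homomorphism $N_{\Gamma_j/Y}|_C\to\cO_C(lH)$. Consider the fixed vector space $H^0(N_{\Gamma_j/Y}|_C\otimes\cO_{\PP^1}(5))$. Killing a given non-zero element of it imposes a number of conditions that tends to infinity with $l$, uniformly in the element. So for large $l$ the differential is injective on this space, and $N_{\Gamma_j/X}|_C\otimes\cO_{\PP^1}(5)$ has no sections. Since $N_{C/X}$ is a subsheaf of $N_{\Gamma_j/X}|_C$, this proves (b).

The morphism $a$ is semismall. By \cite{dCM02}, multiplication by $\sum_k\theta_k$ is therefore an isomorphism $H^2(X,\R)\to H^4(X,\R)$. So a class killed by all $\theta_k$ has $\ch_0=\ch_1=0$. Its $\ch_2$ has degree zero on each $\theta_k$, and is thus determined by its multidegree. As the $d_j$ and $d'_j$ span $L$, we obtain (c).
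\end{proof}

\subsection{Stability manifold of the threefold}
For $z\in U$, define a central charge on $\cN$ by $Z_z(F)=-\chi(F)+z(\ch_2(F))$. Let $\tau_z=(\Coh(X)\cap\cN,Z_z)$, which is slope stability for sheaves on the fibres. Put $E_j=\cO_{C_j}(-1)$, so that $Z_z(E_j)=u_j$.

\begin{Lem}\label{lem:start}
For $z\in U$, the pair $\tau_z$ is the restriction of an element of $\Stab(X)$, and each $E_j$ is isolated for $\tau_z$. The $\tau_z$-stable sheaves supported on $\Gamma_j$ are skyscraper sheaves or line bundles on $C_j$, $C'_j$ or $\Gamma_j$. Moreover $\ext^2(E_j,E_j)\ge10$.
\end{Lem}
\begin{proof}
View $z$ as a complex combination of the hyperplane classes. Its imaginary part is positive on the finitely many contracted curves. So it becomes ample after adding a large multiple of $\sum_k\theta_k$. Proposition \ref{prop:geom} now gives a geometric $\sigma$ whose central charge on $\cN$ is $Z_z$.

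Let $S\in\cN$ be $\sigma$-stable with phase in $(0,1]$, and not a skyscraper sheaf. By Serre duality, $\Hom(S,\cO_x[l])=0$ for all $x\in X$ unless $0\le l\le2$. So $S$ is locally a complex of free modules in degrees $-2,-1,0$. Its support has codimension at least two, so $S$ is a sheaf by the acyclicity lemma. Hence $\res\sigma=\tau_z$.

Let $\cI$ be the ideal of $\Gamma_j$ in $X$. By Proposition \ref{prop:X}(b), the bundles $\cI^l/\cI^{l+1}$ are globally generated and have no $H^1$. So each $\cI/\cI^l$ is globally generated. Its sections act on a stable sheaf killed by $\cI^l$ as nilpotent endomorphisms, hence as zero. Stable sheaves supported on $\Gamma_j$ are therefore $\cO_{\Gamma_j}$-modules. A pure one-dimensional sheaf on a chain of rational curves is a direct sum of line bundles on subchains \cite[Lemma 6.1]{IU05}. This gives the stated list.

By Proposition \ref{prop:X}(b) we have $\Ext^1(E_j,E_j)=H^0(N_{C_j/X})=0$ and $\ext^2(E_j,E_j)\ge h^1(N_{C_j/X})\ge10$. The one-dimensional sheaves in the list have central charges in $\{u_j,v_j,u_j+v_j\}+\Z$, so their phases accumulate only at integers. For $k\in\Z$ we have $\det(u_j,v_j+k)=\det(u_j,v_j)-k\Im u_j\ne0$. Hence $E_j$ is the only one with its phase.

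Finally, stability bounds the degrees of such a line bundle $S$ on its components by a multiple of $1+|\chi(S)|$. So $S$ is an iterated extension of $O(m(S))$ objects, each a shift of $\cO_{C_j}$, of $\cO_{C'_j}$ or of the skyscraper sheaf at the node. This bounds $\hom^\bullet(G,S)/m(S)$ for each $G$. The same bound is clear for skyscraper sheaves.
\end{proof}

The category $\cN$ is the orthogonal sum of its subcategories supported on the connected components of the fibres. Let $\cN_j$ be the summand belonging to $\Gamma_j$. Define $\tau_z^\sharp$ by taking the double tilt of $\tau_z$ at $E_j$ on each $\cN_j$, and keeping $\tau_z$ on the other summands.

\begin{Prop}\label{prop:open}
For $z\in U$, the pair $\tau_z^\sharp$ is the restriction of an element of $\Stab(X)$. The map $\C\times U\to\Stab(\cN)$, $(\lambda,z)\mapsto\lambda\cdot\tau_z^\sharp$, is an open embedding.
\end{Prop}
\begin{proof}
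Start with an extension of $\tau_z$, and apply Theorem \ref{thm:tilt} to $E_1,E_2,\dots$ in turn. The $j$-th step changes the restriction only on $\cN_j$, so the later sheaves stay isolated. This proves the first claim.

The map $z\mapsto\tau_z$ is continuous by Lemma \ref{lem:elem}(a). Since $E_j$ is isolated, the heart $\cP_{\tau_z}((\phi(E_j)-1,\phi(E_j)])\cap\cN_j$ is locally constant in $z$. Hence so is its double tilt. Applying Lemma \ref{lem:elem}(a) on each $\cN_j$, and on the sum of the remaining summands, shows that $z\mapsto\tau_z^\sharp$ is continuous.

The central charge of $\lambda\cdot\tau_z^\sharp$ defines a local homeomorphism $\C\times U\to\Hom(\Lambda_0,\C)$, so our map is a local homeomorphism. It is injective, because the mass and phase of $\cO_x$ for a point $x\notin\Gamma$ determine $\lambda$.
\end{proof}

Let $V\subset\Stab(\cN)$ be the image of this embedding.

\begin{Prop}\label{prop:closed}
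The subset $V$ is closed in $\Stab(\cN)$.
\end{Prop}
\begin{proof}
Suppose $\lambda_\nu\cdot\tau^\sharp_{z_\nu}$ converges to $\tau$. Looking at $\cO_x$ for $x\notin\Gamma$ shows that the $\lambda_\nu$ converge, so we may assume that they are zero. Then $z_\nu\to z$, and $\tau$ has central charge $Z_z$. An object that is $\tau_{z_\nu}^\sharp$-semistable for all large $\nu$ is $\tau$-semistable. We assume that $z\notin U$ and contradict the support property of $\tau$.

Suppose first that $z(d_j)$ is real. Take semistable bundles on $D_j$ whose slopes tend to $z(d_j)$. They are $\tau$-semistable, and $|Z_z(F)|/\|[F]\|$ tends to zero along them. The same applies to $d_j'$. So all $z(d_j)$ and $z(d'_j)$ lie in $\HH$.

Thus for some $j$, the limit of $\det(u_j,v_j)$ is $0$ or $\Im u_j$. We drop the index $j$ and work in $\cN_j$. Put $\mu=\Im v/\Im u\in[\frac12,2]$, evaluated at $z$. For large $\nu$, let $\cP$ be the slicing of $\tau_{z_\nu}$, let $\psi=\phi(E)$, and let $\cA=\cP((\psi-1,\psi])$. Note that $\cA_1=\cP([\psi-1,\psi))$.

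\smallskip
\emph{Claim.} There is an object $S$, independent of $\nu$ and simple in $\cA_2$, whose cycle class contains $C'$ with coefficient $\pm1$, such that
\[Z_z(S)=-cZ_z(E)\quad\text{with}\quad1\le c\le q-1,\qquad\text{where }q=\ext^1(E[-2],S)\ge10.\]

\emph{Case 1: $\det(u,v)\to0$.} The stable sheaves with phase near $\psi$ have central charge $u$, $u+v$ or $v$, in increasing order of phase. Put $F=\cO_{C'}(-1)$. Let $G$ be the line bundle of bidegree $(0,-1)$ on $C\cup C'$, which is an extension $0\to E\to G\to F\to0$. Its proper non-zero saturated subsheaves have charges $u$ and $v+1$, so $G$ is stable. Thus $G[-1]$ is a stable object of minimal phase in $\cA$, and hence is simple.

By \eqref{eq:mut}, $F[-1]$ is simple in $\cA_1$. Applying \eqref{eq:mut} again, $S=G'[-1]$ is simple in $\cA_2$, where $0\to F\to G'\to E\to0$ is the non-split extension. Since $\Ext^3(E,F)=0$, we have $q=\ext^2(E,G')\ge\ext^2(E,E)\ge10$. Here $c=1+\mu\in[\frac32,3]$.

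\emph{Case 2: $\det(u,v)\to\Im u$.} Now the relevant charges are $v+1$, $u+v+1$ and $u$, in increasing order of phase. Let $G$ be the line bundle of bidegree $(-1,-1)$, which is an extension $0\to\cO_{C'}(-2)\to G\to E\to0$. Its proper non-zero saturated subsheaves have charges $v+1$ and $u+1$, so $G$ is stable. It has maximal phase in $\cA_1$, and hence is simple there.

As before, $k=\ext^2(E,G)\ge10$. By \eqref{eq:mut} there is a simple object $S\in\cA_2$ with a triangle $G\to S\to E[-1]^k$. Since $\Ext^4(E,G)=0$, we have $q=\ext^3(E,S)\ge k\ext^2(E,E)\ge10k$. Here $c=k-1-\mu\in[7,k]$. This proves the claim.

\smallskip
Extensions $0\to S^\alpha\to M\to E[-2]^\beta\to0$ in $\cA_2$ correspond to representations of the Kronecker quiver with $q$ arrows $\C^\beta\to\C^\alpha$. As $S$ and $E[-2]$ are simple, subobjects of $M$ correspond to subrepresentations. For all large $\nu$, the $\tau_{z_\nu}^\sharp$-phase of $S$ is smaller than that of $E[-2]$. So $M$ is semistable exactly when no subrepresentation has a larger ratio $\beta/\alpha$. This condition does not depend on $\nu$.

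Such representations exist whenever $\alpha^2+\beta^2<q\alpha\beta$ \cite{Kac80,Kin94}. The claim gives $c^2+1<qc$, so we obtain $\tau$-semistable objects $M$ with $\beta/\alpha$ arbitrarily close to $c$. Their central charge is $(\beta-c\alpha)Z_z(E)$. On the other hand, the classes of $S$ and $E$ are linearly independent, because those of $C$ and $C'$ are. Hence $|Z_z(M)|/\|[M]\|$ tends to zero, which is the desired contradiction.
\end{proof}

\begin{Thm}\label{thm:final}
Let $X$ be the threefold of Proposition \ref{prop:X}. Then $\res^{-1}(V)$ is a connected component of $\Stab(X)$, and it is homotopy equivalent to $K$.
\end{Thm}
\begin{proof}
By Propositions \ref{prop:open} and \ref{prop:closed}, the set $V$ is open and closed in $\Stab(\cN)$ and lies in the image of $\res$. So $\res^{-1}(V)$ is open and closed in $\Stab(X)$. By Proposition \ref{prop:X}(c), we may apply Proposition \ref{prop:homotopy}. Together with \eqref{eq:U} it gives
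\[\res^{-1}(V)\simeq V\cong\C\times U\simeq K.\]
In particular, $\res^{-1}(V)$ is connected.
\end{proof}

\subsection{Further questions}
In our component the phase of $E_j$ exceeds that of a general skyscraper sheaf, although $E_j$ maps onto $\cO_x$ for every $x\in C_j$. This is why the component contains no geometric stability condition.

\begin{Ques}
Does every finite connected complex also occur, up to homotopy, as the distinguished component of \cite{LLL,Che26} for some smooth projective variety?
\end{Ques}

The construction needs numerical relations among disjoint contracted curves. On a surface these are excluded, because the intersection form on the curves contracted by a generically finite morphism is negative definite.

\begin{Ques}
Is there a smooth projective surface whose stability manifold has a non-contractible component?
\end{Ques}

\begin{thebibliography}{LMPSZ25}

\bibitem[AK79]{AK79} A.~Altman and S.~Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979), 775--790.

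\bibitem[Bay19]{Bay19} A.~Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019), 1597--1613.

\bibitem[BB17]{BB17} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017), 75--124.

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem[Che26]{Che26} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem[dCM02]{dCM02} M.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 759--772.

\bibitem[Dur83]{Dur83} A.~Durfee, \emph{Neighborhoods of algebraic sets}, Trans. Amer. Math. Soc. 276 (1983), 517--530.

\bibitem[DV26]{DV} U.~Dutta and N.~Vilches, \emph{Contractibility of stability manifolds of surfaces fibered over curves of positive genus}, arXiv:2612.23461.

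\bibitem[FLZ22]{FLZ} L.~Fu, C.~Li and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022), 5669--5690.

\bibitem[GRRZ26]{GRRZ} F.~Giovenzana, A.-A.~Robotis, F.~Rota and V.~Zuliani, \emph{Stability conditions supported on Lefschetz classes}, arXiv:2608.16013.

\bibitem[HRS96]{HRS} D.~Happel, I.~Reiten and S.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996), no.~575.

\bibitem[Ike21]{Ike21} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021), 136--157.

\bibitem[IU05]{IU05} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. 71 (2005), 385--435.

\bibitem[Kac80]{Kac80} V.~Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. 56 (1980), 57--92.

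\bibitem[Kin94]{Kin94} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994), 515--530.

\bibitem[Li17]{Li17} C.~Li, \emph{The space of stability conditions on the projective plane}, Selecta Math. 23 (2017), 2927--2945.

\bibitem[Li26]{Li26} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+26]{LLL} C.~Li, Zhiyu Liu, Ziqi Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LMPSZ25]{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[Liu21]{Liu21} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021), 135--157.

\bibitem[Mac07]{Mac07} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007), 657--672.

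\bibitem[MW26]{MW} T.~Mao and D.~Wu, \emph{Homotopy realization of hyperplane arrangements in stability manifolds of projective varieties}, arXiv:2612.26741.

\bibitem[Mn\"e88]{Mne88} N.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem[Nor26]{Nor26} A.~Nordskova, \emph{Disconnected $\Stab(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[Oka06]{Oka06} S.~Okada, \emph{Stability manifold of $\PP^1$}, J. Algebraic Geom. 15 (2006), 487--505.

\bibitem[OY26]{OY} G.~Ouchi and T.~Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem[Pol07]{Pol07} A.~Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007), 109--134.

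\end{thebibliography}
\end{document}
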